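\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Non-Pretentious Functions with Very Small Partial Sums]{Non-Pretentious Multiplicative Functions with Very Small Partial Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

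\begin{abstract}
Theorems of Koukoulopoulos, Soundararajan and Sachpazis describe the prime values of a multiplicative function whose partial sums save a power of $\log x$. One might expect much stronger cancellation to force the function to resemble a Dirichlet character. We construct completely multiplicative functions of modulus one which pretend to be no $\chi(n)n^{it}$ and whose partial sums are bounded, up to a factor $x^\eps$, by a local measure of the gaps between primes. These sums are $O(x^\eps)$ for every $\eps>0$ under Cram\'er's conjecture, and unconditionally they are $O(x^{2/15+\eps})$ for almost all $x$. We also construct, unconditionally, such a function with values $\pm1$ and partial sums $O(x^{7/20+\eps})$ for all $x$. In particular, a question of Jung and Lemke Oliver has a negative answer.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a multiplicative function and write $S(x,f)=\sum_{n\le x}f(n)$. Define $\Lambda_f$ by $f\cdot\log=\Lambda_f*f$. Suppose that $|\Lambda_f|\le D\cdot\Lambda$ for a positive integer $D$, and that $S(x,f)\ll x/(\log x)^A$ for some $A>D+1$. Then there is a multiset $\Gamma$ of at most $D$ real numbers for which
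\begin{equation}\label{structure}
\sum_{p\le x}\Big(f(p)+\sum_{\gamma\in\Gamma}p^{i\gamma}\Big)\log p=o(x).
\end{equation}
This is due to Koukoulopoulos \cite{K13} for $D=1$, to Koukoulopoulos and Soundararajan \cite{KS} for $A>D+2$, and to Sachpazis \cite{Sa} in general. A uniform logarithmic version appears in \cite{K26}.

Relation \eqref{structure} does not distinguish a non-principal Dirichlet character, whose partial sums are bounded, from a random multiplicative function, whose partial sums have size roughly $\sqrt x$. Both have $\Gamma=\emptyset$. One would like a stronger converse theorem, in which more cancellation singles out the characters. Call a multiplicative function $f$ with $|f|\le1$ \emph{pretentious} if
\[
\sum_p\frac{1-\Re(f(p)\overline\chi(p)p^{-it})}{p}<\infty
\]
for some Dirichlet character $\chi$ and some $t\in\R$. Jung and Lemke Oliver \cite[Question 1]{JL} asked whether a completely multiplicative $f$ with $|f|\le1$, $\sum_{n\le x}|f(n)|^2\gg x$ and $S(x,f)\ll x^{1/2-\delta}$, where $\delta>0$, must be pretentious. Lemke Oliver \cite{LO} obtained a positive answer for a class of functions defined by Artin symbols. For bounded partial sums, a reduction to the pretentious case is the central step in Tao's solution of the Erd\H os discrepancy problem \cite{Tao}.

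We show that the answer is negative. We show moreover that, unless the primes have unexpectedly long gaps, even the bound $S(x,f)\ll x^\eps$ for every $\eps>0$ does not force $f$ to be pretentious.

Let $\V$ be either the unit circle (the \emph{complex case}) or $\{-1,1\}$ (the \emph{real case}). An interval $(t,t+h]$ with $1\le h\le t$ is \emph{poor} if it contains fewer than $h\exp\{-(\log t)^{1/3}\}$ primes. In the real case we also call it poor if more than $h^{9/10}$ of its integers are divisible by a square exceeding $h$. Put
\[
G(x)=\sup\big(\{1\}\cup\{|J|: J\subseteq[x/2,2x]\text{ is poor},\ \operatorname{dist}(x,J)\le|J|\}\big).
\]
Our main theorem is unconditional. It allows the partial sums to be prescribed, the basic choice being $g=0$.

\begin{theorem}\label{main}
Let $g:\N\to\R$ satisfy $g(n)\ll n^{-c}$ for some $c>0$. In both cases there is a completely multiplicative function $f:\N\to\V$ such that
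\begin{equation}\label{nonpret}
\sum_{p\le x}f(p)\chi(p)\ll_\chi xe^{-\sqrt{\log x}}\quad\text{for every Dirichlet character }\chi,
\end{equation}
and such that, for every $\eps\in(0,1)$ and all $x\ge1$,
\begin{equation}\label{mainbound}
S(x,f)-S(x,g)\ll_\eps x^\eps\max_{m\le x^\eps}G(x/m).
\end{equation}
\end{theorem}

By \eqref{nonpret} and partial summation, $\sum_pf(p)\overline\chi(p)p^{-1-it}$ converges for all $\chi$ and $t$. So $f$ is not pretentious.

\begin{corollary}\label{cor}
The function $f$ of Theorem \ref{main} has the following properties for every $\eps>0$.

\emph{(a)} In the complex case, Cram\'er's conjecture $p_{n+1}-p_n\ll(\log p_n)^2$ implies that
\[
S(x,f)=S(x,g)+O_\eps(x^\eps)\quad\text{for all }x\ge1.
\]

\emph{(b)} In both cases, unconditionally, $|S(x,f)-S(x,g)|\le x^{2/15+\eps}$ for all $x\in[X,2X]$ outside a set of measure $O_\eps(X^{1-\delta})$, where $\delta=\delta(\eps)>0$.

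\emph{(c)} Under the density hypothesis, and so under the Riemann hypothesis, \emph{(b)} holds with $x^\eps$ in place of $x^{2/15+\eps}$.
\end{corollary}

The known bounds for individual prime gaps are too weak for \eqref{mainbound} to beat $\sqrt x$ at every $x$. A different analysis of our construction does achieve this.

\begin{theorem}\label{second}
Let $\eps>0$ and let $g:\N\to\R$ satisfy $g(n)\ll n^{-1/3}$. There is a completely multiplicative function $f:\N\to\{-1,1\}$ which satisfies \eqref{nonpret} and
\[
S(x,f)=S(x,g)+O(x^{7/20+\eps})\quad\text{for all }x\ge1.
\]
Under the Riemann hypothesis, $7/20$ may be replaced by $1/3$.
\end{theorem}

\begin{remark}
For $g=0$, the error in Corollary \ref{cor}(a) cannot be $O(1)$, by \cite{Tao}. We do not know how to remove the hypothesis on prime gaps from that statement.
\end{remark}

\begin{remark}
Our examples have $\Gamma=\emptyset$. This is forced when $f$ is completely multiplicative with values $\pm1$ and $S(x,f)\ll x^{1/2-\delta}$. The only alternative is $L(1,f)=0$. Since $1*f\ge0$, Landau's theorem would then make $\sum_n(1*f)(n)n^{-1/2}$ converge, although $(1*f)(n^2)\ge1$.
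\end{remark}

\subsection*{Notation and definitions}
We write $\tau(n)$ for the number of divisors of $n$, $\omega(n)$ for the number of its distinct prime factors and $P^+(n)$ for the largest of them, with $P^+(1)=1$. We put $f_y(n)=f(n)$ if $P^+(n)\le y$, and $f_y(n)=0$ otherwise. An interval $J$ has length $|J|$ and contains $\pi(J)$ primes. The symbol $\|\cdot\|_q$ is the norm of $\ell^q(\N)$ or of $L^q(0,\infty)$. Implied constants may always depend on $g$. Finally,
\[
\kappa(x)=e^{-\sqrt{\log x}}.
\]

\section{The Ideas Behind the Proofs}

Suppose that $f(p)$ has been chosen for $p\le y$, and let $X=y^{1+\theta}$ with $\theta$ small. An integer $n\le X$ has at most one prime factor above $y$, so
\begin{equation}\label{linear}
S(x,f)=S(x,f_y)+\sum_{m<x/y}f(m)\sum_{y<p\le x/m}f(p)\qquad(y\le x\le X).
\end{equation}
This is linear in the new prime values. M\"obius inversion tells us what their sum over a short interval $J$ must be if $S(x,f)$ is to stay small. We share this sum equally among the primes of $J$, obtaining numbers $b(p)$, and choose $f(p)$ at random with mean close to $b(p)$.

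The difficulty is to keep $b(p)$ small forever. It is essentially an average of $f_y$ over a short interval, multiplied by the reciprocal of the density of the primes. It would be small if the earlier values were independent. They are not, and each stage could amplify the biases of the previous ones.

For Theorem \ref{main} we use the fact that $b(p)$ is a linear form in the values $f(n)$. By complete multiplicativity, substituting one such form into another gives a linear form again. After boundedly many substitutions, the only significant biases that remain come from primes $p\le X^\eta$. A large product of these primes has many factors, and the product of their biases is much smaller than the bias allowed at the current stage. This gain outweighs all the losses.

For Theorem \ref{second} we factor $f$ as the convolution of a random part and a sequence formed from the biases. We control the second factor in $\ell^3$. The random part acts almost boundedly on this space, up to errors whose partial sums have size about $x^{1/3}$.

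The inductive choice of prime values has precedents. It is used for the analytic continuation of Helson zeta functions (see Seip \cite{Seip}), and Klurman, Munsch and Sun \cite{KMS} construct functions whose logarithmic sums are very small along a sequence. Random approximation of a prescribed distribution of primes is used for Beurling primes by Diamond, Montgomery and Vorhauer \cite{DMV}. Ordering by the largest prime factor, as in Lemma \ref{moment}, is a standard device in the study of random multiplicative functions.

\section{Auxiliary Results}

The first lemma is a special case of Shiu's theorem \cite{Shiu}.

\begin{lemma}\label{shiu}
If $\theta>0$, $t\ge2$ and $t^\theta\le h\le t$, then $\sum_{t<n\le t+h}\tau(n)^3\ll_\theta h(\log t)^7$.
\end{lemma}

\begin{lemma}\label{gaps}
The following hold in both cases.

\emph{(a)} If $t$ is large and $(2t)^{21/40}\le h\le t$, then $(t,t+h]$ is not poor. Thus $G(x)\ll x^{21/40}$. Under the Riemann hypothesis, $G(x)\ll_\eps x^{1/2+\eps}$.

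\emph{(b)} Let $\vartheta>2/15$, or let $\vartheta>0$ and assume the density hypothesis. Then the set of $x\in[X,2X]$ with $G(x)>X^\vartheta$ has measure $O_\vartheta(X^{1-\delta})$ for some $\delta=\delta(\vartheta)\in(0,1)$.
\end{lemma}

\begin{proof}
(a) Baker, Harman and Pintz \cite{BHP} proved that $(v,v+v^{21/40}]$ contains $\gg v^{21/40}/\log v$ primes for large $v$. So $(t,t+h]$ contains $\gg h/\log t$ primes. Under the Riemann hypothesis this holds for $h\ge t^{1/2+\eps}$. Separating the cases $\ell\le t^{1/3}$ and $\ell>t^{1/3}$, we see that the number of pairs $(\ell,r)$ with $\ell^2>h$ and $t<\ell^2r\le t+h$ is at most
\[
\sum_{\sqrt h<\ell\le t^{1/3}}\Big(\frac h{\ell^2}+1\Big)+\sum_{r\le2\min\{t^{1/3},\,t/h\}}\Big(\frac h{\sqrt{rt}}+1\Big)\ll\sqrt h+t^{1/3}.
\]
This is $o(h^{9/10})$ for $h\ge\sqrt t$.

(b) Choose $\vartheta'<\min\{\vartheta,1/3\}$ in the same range as $\vartheta$. Let $\mathcal E$ be the set of $v\in[X/2,4X]$ with
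\[
\sum_{v<n\le v+v^{\vartheta'}}\Lambda(n)<v^{\vartheta'}/2.
\]
It has measure $O(X^{1-\delta})$ for some $\delta>0$. This is shown by Gafni and Tao \cite[Theorem 1.2 and the comments after it]{GT}; the unconditional range comes from the zero-density theorem of Guth and Maynard \cite{GM}. Add to $\mathcal E$ the $v$ for which $(v,v+v^{\vartheta'}]$ contains a proper prime power. These have measure $O(X^{5/6})$.

Let $J\subseteq[X/2,4X]$ be poor, with $|J|>X^\vartheta$ and $\operatorname{dist}(x,J)\le|J|$. Suppose first that $J$ has too few primes. Then at least half of $J$ lies in $\mathcal E$, since otherwise averaging over $v\in J$ gives $\pi(J)\gg|J|/\log X$. So the Hardy--Littlewood maximal function of $1_{\mathcal E}$ is $\gg1$ at $x$. By the weak type inequality, such $x$ have measure $O(|\mathcal E|)$.

Suppose next that $J$ has too many multiples of large squares, and that $H\le|J|<2H$. Take the union of the intervals $(n-1,n]$ over the $n\le4X$ divisible by a square exceeding $H$. It has measure $O(XH^{-1/2})$, and its maximal function at $x$ is $\gg H^{-1/10}$. Such $x$ therefore have measure $O(XH^{-2/5})$. Summing over $H=2^jX^\vartheta$ with $j\ge0$ completes the proof.
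\end{proof}

We need two martingale inequalities. Azuma's inequality states that a sum of $n$ real martingale differences, each bounded by $2$, is at least $B>0$ with probability at most $e^{-B^2/(8n)}$. Burkholder's square function inequality \cite{Bu}, followed by Minkowski's inequality, gives
\begin{equation}\label{burk}
\Big(\E\Big|\sum_{i\ge0}d_i\Big|^Q\Big)^{2/Q}\le Q^2\sum_{i\ge0}\big(\E|d_i|^Q\big)^{2/Q}\qquad(Q\ge2)
\end{equation}
for a constant $d_0$ and complex martingale differences $d_1,d_2,\dots$.

\begin{lemma}\label{moment}
Let $(\CF_t)$ be a filtration and let $\xi$ be a random multiplicative function. Suppose that each $\xi(p^j)$ with $j\ge1$ is $\CF_p$-measurable, is bounded by $B$, and satisfies $\E(\xi(p^j)\mid\CF_{p-1})=0$. Then, for $Q\ge2$ and any finitely supported deterministic sequence $a$,
\[
\Big(\E\Big|\sum_na(n)\xi(n)\Big|^Q\Big)^{2/Q}\le Q^2\sum_n|a(n)|^2\tau(n)^2(2BQ)^{2\omega(n)}.
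\]
\end{lemma}

\begin{proof}
The sum equals $a(1)+\sum_pd_p$, where
\[
d_p=\sum_{j\ge1}\xi(p^j)Y_{p,j},\qquad Y_{p,j}=\sum_{P^+(m)<p}a(mp^j)\xi(m).
\]
The $d_p$ are martingale differences. The inequalities of Minkowski and Cauchy--Schwarz give
\[
(\E|d_p|^Q)^{2/Q}\le2B^2\sum_jj^2(\E|Y_{p,j}|^Q)^{2/Q}.
\]
The lemma follows from \eqref{burk} by induction on the largest element of the support of $a$.
\end{proof}

\section{The Construction}

The parameters are a large integer $x_0$ and numbers $\theta_k\in(0,1/10]$ and $\rho_k\in(0,1)$, for $k\ge0$. Set
\[
R_k=\lfloor x_k^{\theta_k}\rfloor,\qquad x_{k+1}=R_kx_k.
\]
We will always have $R_k\ge2$. \emph{Stage $k$} chooses $f(p)$ for $x_k<p\le x_{k+1}$. When discussing this stage we write
\[
y=x_k,\qquad X=x_{k+1},\qquad R=R_k,\qquad L=\log X.
\]

The values $f(p)$ are chosen at random, in increasing order of $p$. Let $\CF_t$ be the $\sigma$-algebra generated by those with $p\le t$. We will specify $\CF_{p-1}$-measurable numbers $\beta(p)$ with $|\beta(p)|<1$. In the real case $\beta(p)$ is real, and $f(p)$ is a sign with conditional mean $\beta(p)$. In the complex case the conditional law of $f(p)$ is harmonic measure on the circle, seen from $\beta(p)$. By the Poisson formula, in the complex case,
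\begin{equation}\label{poisson}
\E\big(P(f(p))\mid\CF_{p-1}\big)=P(\beta(p))\quad\text{for every polynomial }P.
\end{equation}
For $p\le x_0$ we take $\beta(p)=0$. Each stage then has three steps.

\smallskip\noindent\emph{Step 1: the cells.}
Partition $(y,X]$ into the intervals $(X/(m+1),X/m]$ with $1\le m<R$. They have length at least $X^{4/5}$, so none is poor, by Lemma \ref{gaps}(a). Bisect an interval whenever its length is at least $2R$ and neither half is poor, and continue for as long as possible. The resulting intervals are the \emph{cells}. They are deterministic and not poor, and two points of one cell have ratio at most $2$. Every cell $J$ satisfies
\begin{equation}\label{cells}
\pi(J)\ge|J|e^{-L^{1/3}},\qquad R\le|J|\le2RG(v)\quad(v\in J).
\end{equation}
The last inequality holds because either $|J|<2R$ or one half of $J$ is poor.

\smallskip\noindent\emph{Step 2: the targets.}
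We choose a function $U$ of bounded variation on $(0,X]$ which vanishes on $(0,y]$. It depends only on the $f(p)$ with $p\le y$, and it is real in the real case. For $x\le X$ put
\[
E(x)=\sum_{y<n\le x}(f_y-g)(n)-U(x),\qquad W(x)=-\sum_{d<R}\mu(d)f(d)U(x/d).
\]
As $U(x/d)=0$ for $d\ge R$, M\"obius inversion gives
\begin{equation}\label{inversion}
\sum_{m<x/y}f(m)W(x/m)=-U(x).
\end{equation}
For a prime $p$ in a cell $J=(t,t+h]$, and for $y\le v\le X$, define
\[
b(p)=\frac{W(t+h)-W(t)}{\pi(J)},\qquad\Delta(v)=\sum_{y<p\le v}b(p)-W(v).
\]
The function $\Delta$ vanishes at the endpoints of the cells. Hence
\begin{equation}\label{delta}
\Delta(X/m)=0\quad(1\le m<R),\qquad|\Delta(v)|\le2\operatorname{Var}_J W\quad(v\in J),
\end{equation}
where $\operatorname{Var}_J$ is the total variation on the closure of $J$.

\smallskip\noindent\emph{Step 3: the random choice.}
We apply a test to the numbers $b(p)$. Whenever it is passed, we will have
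\begin{equation}\label{test}
|b(p)|+2\rho_k\le\kappa(X)\qquad(y<p\le X).
\end{equation}
Let $\CA_k\in\CF_y$ be the event that the tests of stages $0,\dots,k$ are all passed, and let $\CA_{-1}$ be the certain event. Outside $\CA_k$ we put $\beta(p)=0$ throughout stage $k$. On $\CA_k$ we put
\[
Z(v)=\sum_{y<p\le v}(f(p)-b(p)),\qquad\beta(p)=b(p)-\rho_k\big(\sgn\Re Z(p-1)+i\sgn\Im Z(p-1)\big),
\]
with $\sgn0=0$. On the whole probability space we therefore have
\begin{equation}\label{betabound}
|\beta(p)|\le\kappa(p)\quad\text{for all }p.
\end{equation}

The two theorems use different parameters, functions $U$ and tests. The next proposition applies to both.

\begin{proposition}\label{general}
The function $f$ satisfies \eqref{nonpret} almost surely. Moreover, on $\CA_k$, outside an event of probability at most $X^{-2}$, we have for $y\le x\le X$ that
\begin{equation}\label{increment}
|S(x,f-g)-S(y,f-g)|\le|E(x)|+\sum_{m<x/y}|\Delta(x/m)|+\frac{100RL}{\rho_k}.
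\end{equation}
\end{proposition}

\begin{proof}
By Azuma's inequality and the Borel--Cantelli lemma, almost surely
\[
\sum_{p\le x}(f(p)-\beta(p))\chi(p)\ll_\chi x^{2/3}
\]
for each of the countably many $\chi$. Together with \eqref{betabound}, this proves \eqref{nonpret}.

By \eqref{linear} and \eqref{inversion},
\[
S(x,f-g)-S(y,f-g)=E(x)+\sum_{m<x/y}f(m)\big(\Delta(x/m)+Z(x/m)\big).
\]
It remains to bound $Z$. Let $B=40L/\rho_k$, and suppose that $\CA_k$ holds and $\Re Z(v)>B+2$. Let $p_0$ be the last prime in $(y,v]$ with $\Re Z(p_0-1)\le0$, and let $n$ be the number of primes in $(p_0,v]$. Then $\Re Z(p_0)\le2$, so $n\ge1$ and
\[
\sum_{p_0<p\le v}\Re(f(p)-\beta(p))\ge B+\rho_kn.
\]
For a fixed pair $(p_0,\lfloor v\rfloor)$, this inequality has probability at most
\[
\exp\{-(B+\rho_kn)^2/(8n)\}\le e^{-B\rho_k/2}=X^{-20}.
\]
There are at most $X^2$ pairs. Treating $-\Re Z$ and $\pm\Im Z$ in the same way, we obtain $|Z|\le100L/\rho_k$ outside an event of probability at most $X^{-2}$.
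\end{proof}

\section{Proof of Theorem \ref{main}}

In this section we take $\rho_k=1/R_k$, and the parameters are required to satisfy
\begin{equation}\label{standing}
R_k\ge4/\kappa(x_{k+1})\qquad(k\ge0).
\end{equation}
The test is that $|b(p)|\le\kappa(X)/2$ for all $p\in(y,X]$. It implies \eqref{test}. We choose
\[
U(x)=\sum_{y<n\le x}(f_y-g)(n).
\]
Then $E=0$ and $W(x)=\sum_{y<n\le x}w(n)$, where
\begin{equation}\label{w}
w(n)=-\sum_{d\mid n,\ d<n/y}\mu(d)f(d)(f_y-g)(n/d)\ll\tau(n).
\end{equation}
Here $d<y$, so $f(d)f_y(n/d)=f_y(n)$. For $p$ in a cell $J$, define
\[
\lambda_p(n)=-\frac1{\pi(J)}\sum_{d\mid n,\ d<n/y}\mu(d)\quad\text{if }n\in J\text{ and }P^+(n)\le y,
\]
and $\lambda_p(n)=0$ otherwise. These coefficients are deterministic. By \eqref{cells} and the bound for $g$,
\begin{equation}\label{blinear}
b(p)=\sum_n\lambda_p(n)f(n)+O(y^{-c/2}).
\end{equation}
We also have
\begin{equation}\label{lambda}
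|\lambda_p(n)|\le\frac{\tau(n)e^{L^{1/3}}}{|J|},\qquad\sum_p|\lambda_p(n)|\le\tau(n).
\end{equation}
The last sum may be taken over the primes of all stages, because $n$ lies in at most one cell.

\begin{proposition}\label{key}
For each $\theta\in(0,1/10]$ there is a number $X_0(\theta)$, depending only on $\theta$ and $g$, with the following property. If $\theta_j\ge\theta$ for all $j\le k$ and $x_k\ge X_0(\theta)$, then $\CA_{k-1}\setminus\CA_k$ has probability at most $X^{-2}$.
\end{proposition}

\begin{proof}
In this proof the implied constants, the terms $o(1)$ and the positive constants $c_i$ depend only on $\theta$ and $g$. Put
\[
\eta=(\theta/24)^2,\qquad z=X^\eta.
\]
Call a prime $p$ \emph{large} if $\max\{z,x_0\}<p\le y$. Such a prime belongs to a stage $j<k$ with $x_j\ge\sqrt z$, and then $R_j\ge x_{j+1}^{\theta/2}\ge z^{\theta/2}$. In particular, the large primes lie in $O(1)$ stages. Lemma \ref{shiu} and \eqref{lambda} show that
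\begin{equation}\label{mass}
\sum_n|\lambda_p(n)|\tau(n)^2\le e^{2L^{1/3}}
\end{equation}
if $p$ is large or belongs to stage $k$.

Define a completely multiplicative function $\phi$ as follows. If $p$ is a large prime of stage $j$ and $\CA_j$ holds, let
\begin{equation}\label{phi}
\phi(p)=f(p)-\sum_n\lambda_p(n)f(n).
\end{equation}
Otherwise let $\phi(p)=f(p)$. The sum in \eqref{phi} is $\CF_{p-1}$-measurable, and $|\phi(p)|\le2$. Let $\psi$ be the completely multiplicative function with $\psi(p)=\E(\phi(p)\mid\CF_{p-1})$. By \eqref{betabound}, \eqref{blinear} and the definition of $\beta$, on the whole probability space we have
\begin{equation}\label{psi}
|\psi(p)|\le\kappa(p)\quad(p\le z),\qquad|\psi(p)|\le X^{-c_1}\quad(z<p\le y).
\end{equation}

Fix a prime $p^*\in(y,X]$. We claim that, on $\CA_{k-1}$,
\begin{equation}\label{expansion}
b(p^*)=\sum_NA(N)\phi(N)+O(X^{-c_2}),
\end{equation}
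where $A$ is a deterministic sequence supported on integers $N\le X^2$ with $P^+(N)\le y$, which are squarefree in the real case, and where
\begin{equation}\label{Abounds}
\sum_N|A(N)|\tau(N)^2\le e^{O(L^{1/3})},\qquad\|A\|_\infty\le X^{-\theta/3}.
\end{equation}

\smallskip\noindent\emph{The expansion in the complex case.}
We rewrite $\sum_n\lambda_{p^*}(n)f(n)$ successively in the forms
\[
\sum_{n,r}a_i(n,r)f(n)\phi(r)\qquad(i=0,1,2,\dots),
\]
where $r$ is a product of large primes. Initially only $r=1$ occurs, and $a_0(n,1)=\lambda_{p^*}(n)$. To pass from $a_i$ to $a_{i+1}$, we leave a term unchanged if $n$ has no large prime factor. Otherwise we take $p=P^+(n)$ and substitute
\begin{equation}\label{subst}
f(n)\phi(r)=f(n/p)\phi(rp)+\sum_{n'}\lambda_p(n')f(nn'/p)\phi(r).
\end{equation}
This identity holds on $\CA_{k-1}$ by \eqref{phi}.

Each $n'$ in \eqref{subst} has at most $1/\eta$ large prime factors, counted with multiplicity, and they belong to earlier stages than $p$. Number the stages that contain large primes by $s=1,2,\dots$, and give the large primes of the $s$th one the weight $(2/\eta)^s$. The total weight of the large prime factors of $n$ is initially $O(1)$, and each substitution reduces it by at least $1$. So the process ends after at most $K=O(1)$ rounds. Since $n'\le2p$, we always have $nr\le2^KX\le X^2$.

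By \eqref{mass} and the inequality $\tau(mm')\le\tau(m)\tau(m')$, a round multiplies
\[
\sum_{n,r}|a_i(n,r)|\tau(nr)^2
\]
by at most $1+e^{2L^{1/3}}$. A given pair $(n,r)$ can arise only from itself, from $(np,r/p)$ with $p\mid r$, or from $(np/n',r)$ with $n'\mid n$. So \eqref{lambda} gives
\[
|a_{i+1}(n,r)|\le\Big(1+\omega(r)+\sum_{n'\mid n}\tau(n')\Big)\max|a_i|\le X^{o(1)}\max|a_i|.
\]
Also $\max|a_0|\le X^{-\theta/2}$, by \eqref{lambda} and $|J|\ge R$. At the end $f(n)\phi(r)=\phi(nr)$, and $N=nr$ determines $(n,r)$. This proves the claim in the complex case, with $\|A\|_\infty\le X^{-\theta/2+o(1)}$.

\smallskip\noindent\emph{The expansion in the real case.}
Let $\ell(n)$ be the largest integer whose square divides $n$, and put $Y=z^{1/(2K+1)}$. We run the same process, but discard some terms. At the start we discard the $n$ with $\ell(n)>Y$. In \eqref{subst} we discard the $n'$ with $\ell(n')>Y$ or $\gcd(n',nr/p)>Y$.

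The cell $J$ of $p$ is not poor, and $|J|\ge z^{\theta/2}$. So the number of discarded $n'\in J$ is
\[
\ll|J|/Y+|J|^{9/10}+\tau(nr)(|J|/Y+1)\ll|J|X^{-c_3}.
\]
The same bound holds at the start. Since $\phi(r)\ll1$, it follows from \eqref{lambda} that all discarded terms together contribute $O(X^{-c_3/2})$. The bounds for the $a_i$ remain valid.

We have $\ell(mn')\le\ell(m)\ell(n')\gcd(m,n')$. Hence every surviving $N=nr$ satisfies $\ell(N)\le Y^{2K+1}=z$, and so $\phi(\ell(N)^2)=f(\ell(N))^2=1$. We may therefore replace $N$ by $N/\ell(N)^2$. Collecting equal terms does not increase the sum in \eqref{Abounds}, and it multiplies $\|A\|_\infty$ by at most $z$. This proves the claim in the real case.

\smallskip\noindent\emph{Estimation of the expansion.}
Define a multiplicative function $\xi$ by
\[
\xi(p^j)=\phi(p^j)-\E(\phi(p^j)\mid\CF_{p-1})\quad\text{if }p^j\le X^2,
\]
and $\xi(p^j)=0$ otherwise. An integer $m\le X^2$ has at most $2/\eta$ large prime factors. So $\xi(m)\ll2^{\omega(m)}$ for such $m$, and Lemma \ref{moment} applies with $B=O(1)$. For $N$ in the support of $A$,
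\[
\phi(N)=\sum_{dm=N,\ \gcd(d,m)=1}\psi(d)\xi(m).
\]
This follows from \eqref{poisson} in the complex case, and from $N$ being squarefree in the real case.

Suppose that $d>X^{\theta/12}$. If $P^+(d)>z$, then $|\psi(d)|\le X^{-c_1}$ by \eqref{psi}. Otherwise $\sqrt{\log p}\ge\log p/\sqrt{\log z}$ for every $p\mid d$, and so
\[
|\psi(d)|\le\exp\Big\{-\frac{\log d}{\sqrt{\log z}}\Big\}\le e^{-2\sqrt L}.
\]
By \eqref{Abounds}, these $d$ contribute at most $\exp\{-2\sqrt L+O(L^{1/3})\}$ to \eqref{expansion}.

The remaining $d$ contribute at most
\[
\Sigma=\sum_{d\le X^{\theta/12}}\Big|\sum_{\gcd(m,d)=1}A(dm)\xi(m)\Big|.
\]
Take $Q=100/\theta$. By \eqref{Abounds} we have $\|A\|_2\le X^{-\theta/6+o(1)}$, so Lemma \ref{moment} gives $(\E\Sigma^Q)^{1/Q}\le X^{-\theta/12+o(1)}$. By Markov's inequality, $\Sigma\le X^{-\theta/24}$ outside an event of probability at most $X^{-4}$. Outside this event, and on $\CA_{k-1}$,
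\[
|b(p^*)|\le e^{-2\sqrt L+O(L^{1/3})}+X^{-\theta/24}+O(X^{-c_2})\le\kappa(X)/2.
\]
A union bound over $p^*$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enlarge the numbers $X_0(1/i)$, $i\ge10$, so that they increase to infinity and so that $\lfloor y^{1/i}\rfloor\ge4/\kappa(y^2)$ for $y\ge X_0(1/i)$. Take a large $x_0\ge X_0(1/10)$. Given $x_k$, let $\theta_k=1/i$, where $i$ is the largest integer with $X_0(1/i)\le x_k$. Then \eqref{standing} holds, and $\theta_k$ tends monotonically to $0$. Proposition \ref{key} applies at every stage, with $\theta=\theta_k$.

Since $\sum_k2x_{k+1}^{-2}<1$, there is an outcome in which \eqref{nonpret} holds, every test is passed, and \eqref{increment} holds at every stage. Fix such an outcome. We have $R=X^{o(1)}$ as $k\to\infty$. Taking $x=X$ in \eqref{increment} and using \eqref{delta}, we get
\[
|S(x_{k+1},f-g)-S(x_k,f-g)|\le100R^2L\le x_{k+1}^{o(1)}.
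\]
Summing over the stages gives $|S(x_k,f-g)|\le x_k^{o(1)}$. Finally, \eqref{cells}, \eqref{delta} and \eqref{w} show that $|\Delta(v)|\le X^{o(1)}G(v)$ for $y<v\le X$. Inserting these bounds in \eqref{increment} proves \eqref{mainbound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In the complex case Cram\'er's conjecture gives $G(x)\ll(\log2x)^2$, which proves (a). Now let $\vartheta$ and $\delta$ be as in Lemma \ref{gaps}(b), and let $0<\eps'<\delta/4$. The $x\in[X,2X]$ with $G(x/m)>X^\vartheta$ for some $m\le(2X)^{\eps'}$ have measure
\[
\ll\sum_{m\le(2X)^{\eps'}}m(X/m)^{1-\delta}\ll X^{1-\delta/2}.
\]
For all other $x\in[X,2X]$, \eqref{mainbound} gives $S(x,f-g)\ll X^{\vartheta+\eps'}$. This proves (b) and (c).
\end{proof}

\section{Proof of Theorem \ref{second}}

We work in the real case. Suppose that $G(x)\ll x^\vartheta$, where $1/2\le\vartheta\le1$, and fix $\eps\in(0,1/100]$. We will obtain
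\begin{equation}\label{goal}
S(x,f-g)\ll x^{2\vartheta/3+30\eps}.
\end{equation}
By Lemma \ref{gaps}(a), this implies the theorem. Implied constants may now depend on $\eps$, and $x_0$ is large in terms of $\eps$ and $g$. Take
\[
\theta_k=10\eps,\qquad\rho_k=x_{k+1}^{-1/3},\qquad\eta_k=\eps+\sum_{j<k}(\log x_j)^{-1/10}.
\]
As $\log x_j$ grows geometrically, we have $\eps\le\eta_k\le2\eps$ and $k\ll\log L$. The test of stage $k$ is
\begin{equation}\label{test2}
\sum_{y<p\le X}|b(p)|^3p^{-3\eta_{k+1}}\le2^{-k}.
\end{equation}
Since $b$ is constant on each cell $J$, the test gives $|b(p)|^3\le X^{6\eps}/\pi(J)\le X^{-2\eps}$, and so it implies \eqref{test}.

Fix $k$, and write $\eta=\eta_k$ and $\CL=\exp(L^{3/4})$. For a sequence or function $u$, let $\|u\|_*$ be the $\ell^3$ or $L^3$ norm of $u(v)v^{-\eta}$.

We first separate the biases from the rest of $f$. Let $\xi$ be the multiplicative function which is supported on the squarefree $n$ with $P^+(n)\le y$ and has $\xi(p)=f(p)-\beta(p)$ for $p\le y$. Then
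\[
f_y=\gamma_1*\alpha_1,\qquad\mu f_y=\gamma_2*\alpha_2,
\]
where $\gamma_1,\alpha_1,\gamma_2,\alpha_2$ have the respective Euler factors
\[
\frac{1+\xi(p)p^{-s}}{1-p^{-2s}},\qquad\frac{1+f(p)p^{-s}}{1+\xi(p)p^{-s}},\qquad1-\xi(p)p^{-s},\qquad\frac{1-f(p)p^{-s}}{1-\xi(p)p^{-s}}
\]
for $p\le y$, and the factor $1$ for $p>y$. Thus $\gamma_1(r\ell^2)=\xi(r)$ when $r$ is squarefree and $P^+(\ell)\le y$. Also $|\gamma_i|\le\tau$ and $|\alpha_i(p^j)|\le2^{j-1}|\beta(p)|$.

On $\CA_{k-1}$, the earlier tests give
\[
\sum_{p\le y}|\beta(p)|^3p^{-3\eta}\le4\sum_{j<k}\big(2^{-j}+x_j^{-3\eps}\big)\ll1.
\]
We have $\beta(p)=0$ for $p\le x_0$, and $p^{3\eta}\ge16$ for $p>x_0$. Therefore, on $\CA_{k-1}$,
\begin{equation}\label{alpha}
\|\alpha_i\|_*^3\le\prod_{p\le y}\big(1+2|\beta(p)|^3p^{-3\eta}\big)\ll1\qquad(i=1,2).
\end{equation}

For a sequence $a$, a function $u$ on $(0,\infty)$ and $T\ge1$, define
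\[
(a\star u)(v)=\sum_m\frac{a(m)}mu\Big(\frac vm\Big),\qquad
P_Tu(v)=\frac Tv\int_{ve^{-1/T}}^vu,\qquad
P_Ta(v)=\frac Tv\sum_{ve^{-1/T}<n\le v}a(n).
\]
These operations are multiplicative convolutions. In particular, $P_T(a\star u)=a\star P_Tu$ and $P_T(a*a')=a\star P_Ta'$. Moreover,
\begin{equation}\label{primitive}
\int_0^xP_Ta=T\int_0^{1/T}S(xe^{-s},a)\,ds,
\end{equation}
and the same holds for functions, with integrals in place of partial sums. Below, $M$ and $D$ run over the powers of two in $[1,X]$. We write $\gamma_{i,M}$ for the restriction of $\gamma_i$ to $[M,2M)$, and define $\alpha_{1,D}$ likewise.

\begin{lemma}\label{random}
Outside an event of probability at most $X^{-2}$, the following hold for every $M$.

\emph{(a)} For $i=1,2$, $q=2,3$ and every $u\in L^q$, we have $\|\gamma_{i,M}\star P_Xu\|_q\ll\CL\|u\|_q$.

\emph{(b)} For every interval $I$, we have $|\sum_{m\in I}\gamma_{1,M}(m)|\le X^\eps(1+|I|)^{1/2}$.
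\end{lemma}

\begin{proof}
(a) Let $H(t)=\sum_m\gamma_{i,M}(m)m^{-1/2-it}$. This is a linear form in the $\xi(r)$ with $r<2X$, whose coefficients are $O(r^{-1/2})$. With $Q=L^{1/3}$, Lemma \ref{moment} gives
\[
(\E|H(t)|^Q)^{2/Q}\ll Q^2\prod_{p<2X}\Big(1+\frac{64Q^2}p\Big)\le e^{O(L^{2/3}\log L)}.
\]
So $|H(t)|>\CL$ with probability at most $\exp(-L^{13/12}/2)$. Take a union bound over $i$, $M$ and the multiples $t$ of $1/X$ with $|t|\le X^2$. Trivially $H(t),H'(t)\ll X^{2/3}$ for all $t$. Hence, outside an event of probability at most $X^{-3}$, we have $H(t)\ll\CL$ for all $|t|\le X^2$.

Under the transform $u\mapsto\int_0^\infty u(v)v^{-s}\,dv$, with $s=1/2+it$, our operator becomes multiplication by
\[
H(t)\cdot\frac{X(1-e^{-s/X})}s\ll|H(t)|\min\{1,X/|t|\}\ll\CL.
\]
Plancherel's theorem gives the case $q=2$. On $L^\infty$ the operator has norm at most $\sum_{m<2X}\tau(m)/m\ll L^2$. The Riesz--Thorin theorem now gives the case $q=3$.

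(b) It is enough to treat the $O(X^2)$ closed intervals $I\subseteq[M,2M)$ with integer endpoints. The coefficient of $\xi(r)$ in the sum is at most
\[
N_r=\#\{\ell:r\ell^2\in I\}\le1+|I|/\sqrt{rM}.
\]
Summing over squarefree $r$, we find that
\[
\sum_rN_r^2\le\sum_rN_r+2\sum_{r<2M}\frac{|I|^2}{rM}\ll(1+|I|)L.
\]
The assertion follows from Lemma \ref{moment} with $Q=10/\eps$ and Markov's inequality.
\end{proof}

We now choose $U$. For each pair $(M,D)$ with $y/4<MD\le X$, put
\[
N=MD,\qquad T=\max\{D,(ND)^{1/3}X^{-\eps}\},\qquad F_{M,D}=\gamma_{1,M}*\alpha_{1,D},
\]
and
\[
u_{M,D}=P_XP_TF_{M,D}=\gamma_{1,M}\star P_XP_T\alpha_{1,D}.
\]
There are $O(L^2)$ pairs, and $f_y=\sum_{M,D}F_{M,D}$ on $(y,X]$. Let
\[
u(v)=\Big(\sum_{M,D}u_{M,D}(v)-g(\lceil v\rceil)\Big)1_{(y,X]}(v),\qquad U(x)=\int_0^xP_Xu.
\]
Then $W(x)=\int_0^xw$ for $x\le X$, where $w$ is now the restriction of $-(\mu f_y)\star P_Xu$ to $(y,X]$.

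\begin{proposition}\label{cubic}
Suppose that $\CA_{k-1}$ and the conclusions of Lemma \ref{random} hold. Then $\|w\|_*\ll\CL^3$, and $E(x)\ll X^{1/3+6\eps}$ for $y\le x\le X$.
\end{proposition}

\begin{proof}
Fix a pair $(M,D)$, and write $a=\alpha_{1,D}$ and $F=F_{M,D}$. Then $F$ is supported on $[N,4N)$, and $\|a\|_3\ll D^\eta$ by \eqref{alpha}. We first show that
\begin{equation}\label{pieces}
\|u_{M,D}\|_3\ll\CL\|a\|_3,\qquad\sum_{n\in I}F(n)\ll X^{1/3+3\eps}\|a\|_3
\end{equation}
for all intervals $I$ of length $O(N/T)$.

Each $a(d)$ contributes to $P_Ta$ a term of size $O(|a(d)|T/D)$, supported on an interval of length $O(D/T)$ beginning at $d$. Since $T\ge D$, these intervals have bounded overlap. So
\begin{equation}\label{bumps}
\|P_Ta\|_q\ll(T/D)^{1-1/q}\|a\|_q\qquad(q=2,3).
\end{equation}

Suppose that $T=D$. The first bound in \eqref{pieces} follows from \eqref{bumps} and Lemma \ref{random}(a). In this case $M\le DX^{3\eps}$, whence $M^2\le X^{1+3\eps}$, and $|I|\ll M$. Among the pairs $(m,d)$ with $md\in I$, each $m\in[M,2M)$ occurs $O(1)$ times and each $d\in[D,2D)$ occurs $O(X^{3\eps})$ times. As $\gamma_{1,M}\ll X^\eps$, H\"older's inequality gives
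\[
\sum_{n\in I}F(n)\ll X^\eps M^{2/3}\big(X^{3\eps}\|a\|_3^3\big)^{1/3}\ll X^{1/3+3\eps}\|a\|_3.
\]

Suppose instead that $T=(ND)^{1/3}X^{-\eps}>D$. Then $D<\sqrt N$, and so $TD\le N$. Lemma \ref{random}(b) and the bound $\|a\|_1\le D^{2/3}\|a\|_3$ give
\[
\sum_{n\in I}F(n)\ll X^\eps\Big(\frac N{TD}\Big)^{1/2}D^{2/3}\|a\|_3=X^{3\eps/2}N^{1/3}\|a\|_3.
\]
This proves the second bound in \eqref{pieces}. Since $P_X$ is a contraction on $L^\infty$, it also shows that
\[
\|u_{M,D}\|_\infty\ll X^{3\eps/2}TN^{-2/3}\|a\|_3.
\]
By Lemma \ref{random}(a), \eqref{bumps} and the bound $\|a\|_2\le D^{1/6}\|a\|_3$,
\[
\|u_{M,D}\|_2^2\ll\CL^2TD^{-2/3}\|a\|_3^2.
\]
Multiplying the last two estimates, we get
\[
\|u_{M,D}\|_3^3\ll\CL^2X^{3\eps/2}T^2(ND)^{-2/3}\|a\|_3^3=\CL^2X^{-\eps/2}\|a\|_3^3.
\]
This completes the proof of \eqref{pieces}.

The function $u_{M,D}$ vanishes below $D$, so $\|u_{M,D}\|_*\ll D^{-\eta}\CL\|a\|_3\ll\CL$. As $g(n)\ll n^{-1/3}$, we deduce that
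\[
\|u\|_*\ll L^2\CL,\qquad\|u\|_3\ll X^{3\eps}.
\]
By \eqref{primitive} and $T\le X$, the integral $\int_0^xu_{M,D}$ is an average of $S(x',F)$ over $xe^{-2/T}\le x'\le x$. By \eqref{pieces}, it equals $S(x,F)+O(X^{1/3+5\eps})$. Similarly, for $y\le x\le X$,
\[
\Big|U(x)-\int_y^xu\Big|\le\int_{x-1}^x|u|\le\|u\|_3.
\]
Summing over the pairs $(M,D)$ proves the bound for $E$.

Finally, $w=-\alpha_2\star\sum_M\gamma_{2,M}\star P_Xu$ on $(y,X]$. Split $u$ into $O(L)$ pieces supported on intervals $[V,2V)$. The image of such a piece under $\gamma_{2,M}\star P_X$ vanishes below $V$. So Lemma \ref{random}(a) gives
\[
\|\gamma_{2,M}\star P_Xu\|_*\ll L\CL\|u\|_*.
\]
Replacing a function $h(v)$ by $h(v/d)/d$ multiplies $\|h\|_*$ by $d^{-\eta-2/3}$. Only $d\le X$ affect $w$, and H\"older's inequality and \eqref{alpha} give
\[
\sum_{d\le X}|\alpha_2(d)|d^{-\eta-2/3}\le\|\alpha_2\|_*\Big(\sum_{d\le X}\frac1d\Big)^{2/3}\ll L.
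\]
Hence $\|w\|_*\ll L^5\CL^2\ll\CL^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Assume the hypotheses of Proposition \ref{cubic}. For every cell $J$, H\"older's inequality and \eqref{cells} give
\[
\sum_{p\in J}|b(p)|^3=\frac1{\pi(J)^2}\Big|\int_Jw\Big|^3\le e^{2L^{1/3}}\int_J|w|^3.
\]
The left side of \eqref{test2} is therefore
\[
\ll y^{-3(\eta_{k+1}-\eta_k)}e^{2L^{1/3}}\|w\|_*^3\ll\exp\{-3(\log y)^{9/10}+10L^{3/4}\}.
\]
Since $k\ll\log L$ and $x_0$ is large, the test is passed. Thus $\CA_{k-1}\setminus\CA_k$ lies in the exceptional event of Lemma \ref{random}.

It follows that there is an outcome in which \eqref{nonpret} holds, and in which \eqref{increment} and the conclusions of Proposition \ref{cubic} hold at every stage. For $v$ in a cell $J$, \eqref{cells} and \eqref{delta} then give
\[
|\Delta(v)|\le2|J|^{2/3}\|w\|_3\ll(RX^\vartheta)^{2/3}X^{3\eps}.
\]
Since $R\le X^{10\eps}$ and $2\vartheta/3\ge1/3$, estimate \eqref{increment} becomes
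\[
S(x,f-g)-S(y,f-g)\ll X^{2\vartheta/3+20\eps}\qquad(y\le x\le X).
\]
Here $X\le y^{1+10\eps}$. Summing over the stages gives \eqref{goal}, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHP} R. C. Baker, G. Harman and J. Pintz, \emph{The difference between consecutive primes, II}, Proc. London Math. Soc. (3) 83 (2001), 532--562.

\bibitem{Bu} D. L. Burkholder, \emph{Sharp inequalities for martingales and stochastic integrals}, Ast\'erisque 157--158 (1988), 75--94.

\bibitem{DMV} H. G. Diamond, H. L. Montgomery and U. M. A. Vorhauer, \emph{Beurling primes with large oscillation}, Math. Ann. 334 (2006), 1--36.

\bibitem{GT} A. Gafni and T. Tao, \emph{On the number of exceptional intervals to the prime number theorem in short intervals}, arXiv:2505.24017.

\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.

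\bibitem{JL} J. Jung and R. J. Lemke Oliver, \emph{Pretentiously detecting power cancellation}, Math. Proc. Cambridge Philos. Soc. 154 (2013), 481--498; arXiv:1111.1921.

\bibitem{KMS} O. Klurman, M. Munsch and Y.-C. Sun, \emph{Small values of signed harmonic sums and logarithmic means of multiplicative functions}, arXiv:2605.04694.

\bibitem{K13} D. Koukoulopoulos, \emph{On multiplicative functions which are small on average}, Geom. Funct. Anal. 23 (2013), 1569--1630.

\bibitem{K26} D. Koukoulopoulos, \emph{A logarithmic structure theorem for multiplicative functions with small partial sums}, arXiv:2605.01412.

\bibitem{KS} D. Koukoulopoulos and K. Soundararajan, \emph{The structure of multiplicative functions with small partial sums}, Discrete Anal. 2020, Paper No. 6.

\bibitem{LO} R. J. Lemke Oliver, \emph{Multiplicative functions dictated by Artin symbols}, Acta Arith. 161 (2013), 21--31.

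\bibitem{Sa} S. Sachpazis, \emph{On multiplicative functions with small partial sums}, arXiv preprint, 2022.

\bibitem{Seip} K. Seip, \emph{Universality and distribution of zeros and poles of some zeta functions}, J. Anal. Math. 141 (2020), 331--381.

\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{Tao} T. Tao, \emph{The Erd\H os discrepancy problem}, Discrete Anal. 2016, Paper No. 1.

\end{thebibliography}

\end{document}
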